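# The order problem for moment problems and canonical systems, eigenvalue by eigenvalue

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a two-dimensional canonical system with Hamiltonian $H$, let $V_n$ be the maximum of $\prod_j(\det\int_{I_j}H)^{1/2}$ over all partitions into $n$ intervals. We prove that $V_{n-1}/V_n$ is the modulus of the $n$-th eigenvalue, up to an absolute constant and an index shift of at most one. No regularity, growth or endpoint condition is imposed. This decides membership of the resolvent in every operator ideal. We also express $\prod_n(1+r^2/\lambda_n^2)$ as a series of integrals of nonnegative functions, which characterises regular eigenvalue asymptotics of every order $0<\rho<2$. For an arbitrary indeterminate moment problem we obtain the order, and the exact logarithmic and double logarithmic types, from the recurrence coefficients.

## 1. Introduction

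### 1.1 Setting

Berg and Szwarc [BS] studied how the recurrence coefficients of an indeterminate moment problem determine the growth of its Nevanlinna matrix. This is a special case of the problem of reading off the eigenvalue distribution of a canonical system
$$
y'=zJHy,\qquad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad H=\begin{pmatrix}h_1&h_3\\h_3&h_2\end{pmatrix}\ge0,
$$
from $H$. Throughout, $H$ is real and locally integrable on an interval $(a,b)$. Jacobi matrices, strings, and Sturm–Liouville and Dirac operators can all be written in this form.

We use the standard operator model [Rem]. The space $L^2(H)$ has norm $\|f\|^2=\int f^*Hf$. The minimal relation $T_{\min}$ is the closure of the set of pairs $(y,f)$ with $y$ absolutely continuous and compactly supported and $y'=JHf$. It is symmetric, with equal deficiency indices $\delta\le2$. A *realisation* is a self-adjoint extension $T$ of $T_{\min}$. If $E_T$ is its spectral measure, put
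$$
|\lambda_n|=\inf\{c\ge0:\ \operatorname{rank}E_T([-c,c])\ge n\},\qquad \inf\emptyset=\infty .
$$
When the spectrum is discrete, these are the moduli of the eigenvalues in increasing order. Write $n(r)=\#\{n:|\lambda_n|\le r\}$ and
$$
\Omega(s,t)=\int_s^tH,\qquad \nu(s,t)=\sqrt{\det\Omega(s,t)} .
$$
We also write $\Omega(I)$ and $\nu(I)$ for an interval $I$.

### 1.2 What was known

- Berg and Szwarc [BS] found the order, logarithmic order and double logarithmic order when the off-diagonal recurrence coefficients are log-convex or log-concave and the diagonal is small. Pruckner, Romanov and Woracek [PRW] showed that without regularity the classical lower bound of Livšic for the order can be strict.
- Kac [Ka] treated strings. Romanov [Ro] proved a general upper bound for the order, which is exact for strings.
- Romanov and Woracek [RW] characterised discreteness of the spectrum for systems with one regular endpoint. They also characterised summability and limit superior conditions for comparison functions of order greater than $1$. Their method necessarily stops at the trace class.
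- The strongest general result for sparser spectra is due to Langer, Reiffenstein and Woracek [LRW]. They determine $\log\prod_n(1+r^2/\lambda_n^2)$ up to universal multiplicative constants, by an integral built from $\det\Omega$ and its inverse functions. This gives a criterion for the Schatten classes $\mathfrak S_p$, $0<p<2$. For integrable $H$ they also give a partition algorithm that is accurate up to a factor $\log r$.

See [ReW] for a survey, including the applications to moment problems.

These results measure the density of the spectrum but do not locate individual eigenvalues. For example, an estimate of $\log\prod(1+r^2/\lambda_n^2)$ up to unspecified constants does not distinguish $\lambda_n=2^n$ from $\lambda_n=4^n$, and so cannot give a logarithmic type. The authors of [LRW] state that their method cannot characterise actual eigenvalue asymptotics. They also express the belief that no plain and simple formula relates $n(r)$ to $H$ when $n(r)=o(r)$.

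### 1.3 Results

For a compact interval $I=[s,t]\subset(a,b)$ put $V_0(I)=1$ and
$$
V_n(I)=\max_{s=t_0\le t_1\le\dots\le t_n=t}\ \prod_{j=1}^n\nu(t_{j-1},t_j),\qquad
\Lambda_n(I)=\frac{V_{n-1}(I)}{V_n(I)},
$$
with $\Lambda_n(I)=\infty$ if $V_n(I)=0$. By Lemma 6 below, $\Lambda_n(I)$ is nondecreasing in $n$ and nonincreasing in $I$. Define
$$
\Lambda_n=\lim_{I\uparrow(a,b)}\Lambda_n(I).
$$
If $H$ is integrable, then by continuity $\Lambda_n=V_{n-1}/V_n$, where $V_n=V_n([a,b])$.

**Theorem 1.** *For every $H$, every realisation and every $n>\delta$,*
$$
2^{-9}\Lambda_{n+1-\delta}\ \le\ |\lambda_n|\ \le\ 3\Lambda_{n+1}.
$$
*In particular, $2^{-9}\Lambda_{n-1}\le|\lambda_n|\le3\Lambda_{n+1}$ for all $n\ge3$.*

The approximation numbers of $(T-i)^{-1}$ are $(1+|\lambda_n|^2)^{-1/2}$, and $|\lambda_n|\to\operatorname{dist}(0,\sigma_{\rm ess}(T))$. The following is therefore immediate.

**Corollary 2.** *Let $\Lambda_\infty=\lim\Lambda_n$. Then $2^{-9}\Lambda_\infty\le\operatorname{dist}(0,\sigma_{\rm ess}(T))\le3\Lambda_\infty$. For every nonzero two-sided operator ideal $\mathfrak J$,*
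$$
(T-i)^{-1}\in\mathfrak J\iff\operatorname{diag}\big((1+\Lambda_n)^{-1}\big)\in\mathfrak J .
$$

For the next two theorems we use the usual normalisation:

**(N)** $H$ is integrable near $a$, and $0<\int_a^bh_1<\infty$. The realisation $T$ is given by $y_1(a)=0$ and, if $H$ is integrable, by $y_2(b)=0$.

Up to a rotation and a change of boundary conditions, this covers all nontrivial systems with a regular endpoint and discrete spectrum [RW]. Changing the boundary conditions changes $n(r)$ by at most $2$. Put
$$
k(s,t)=h_1(s)h_2(t)+h_2(s)h_1(t)-2h_3(s)h_3(t)\ \ge 0,
$$
$c_0=1$, and
$$
c_n=2^n\int_{a<x_1<\dots<x_{2n}<b}h_2(x_1)\,\prod_{i=1}^{n-1}k(x_{2i},x_{2i+1})\;h_1(x_{2n})\,dx .
$$
It is known that $\sum|\lambda_n|^{-2}<\infty$ if and only if $c_1<\infty$ [KW].

**Theorem 3.** *Assume (N) and $c_1<\infty$. Then*
$$
\prod_n\Big(1+\frac{r^2}{\lambda_n^2}\Big)=\sum_{n\ge0}c_nr^{2n}.\tag{1}
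$$
*Let $g$ be regularly varying of index $\rho\in(0,2)$, and put $\gamma_\rho=\frac{\pi\rho/2}{\sin(\pi\rho/2)}$. Then, as $r\to\infty$,*
$$
n(r)\sim g(r)\iff\#\{n\ge1:\ 0<c_{n-1}\le r^2c_n\}\sim\gamma_\rho\, g(r).
$$
*In particular, for $0<\sigma<\infty$,*
$$
n(r)\sim\sigma r^\rho\iff\lim_{n\to\infty}n\,c_n^{\rho/2n}=e\gamma_\rho\sigma .\tag{2}
$$

For Schatten classes the maximisation in Theorem 1 can be removed. If $H$ is integrable on $I$, let $\mathcal D(I)$ consist of $I$ and all intervals obtained from it by repeated bisection into two parts with equal $\int\operatorname{tr}H$.

**Theorem 4.** *(a) If $H$ is integrable and $p>0$, then*
$$
\sum_{\lambda_n\neq0}|\lambda_n|^{-p}<\infty\iff\sum_{I\in\mathcal D([a,b])}\nu(I)^p<\infty .
$$
*(b) Assume (N) and $0<p\le1$. Let $K_1,K_2,\dots$ be consecutive intervals starting at $a$ with $\int_{K_j}h_1=2^{-j}\int_a^bh_1$. Put $\omega_j=(\int_{K_j}h_1\int_{K_j}h_2)^{1/2}$. Then*
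$$
\sum_n|\lambda_n|^{-p}<\infty\iff\sum_j\Big(\omega_j^p+\sum_{I\in\mathcal D(K_j)}\nu(I)^p\Big)<\infty .
$$

Now consider an indeterminate Hamburger moment problem with recurrence
$$
zP_n=b_nP_{n+1}+a_nP_n+b_{n-1}P_{n-1},
$$
polynomials of the second kind $Q_n$, and Nevanlinna functions $A,B,C,D$. Put $K_{pq}=P_p(0)Q_q(0)-P_q(0)Q_p(0)$. These numbers are computed directly from the recurrence coefficients:
$$
K_{pp}=0,\qquad K_{p,p+1}=1/b_p,\qquad b_qK_{p,q+1}+a_qK_{pq}+b_{q-1}K_{p,q-1}=0\quad(q>p).
$$
Define $U_0=1$ and
$$
U_n=\sup_{0\le k_0<\dots<k_n}\ \prod_{i=1}^n\Big(\sum_{k_{i-1}\le p<q\le k_i}K_{pq}^2\Big)^{1/2}.
$$
As in [BS], logarithmic order $\alpha$ and type $\tau$ refer to the scale $\tau(\log r)^{\alpha+1}$ for the logarithm of the maximum modulus. Double logarithmic order and type refer to the scale $\tau(\log\log r)^\alpha\log r$.

**Theorem 5.** *For every indeterminate moment problem the following hold.*

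*(a) The problem has the same order, logarithmic order and double logarithmic order as the entire function $\sum U_nz^n$. In particular,*
$$
\rho=\limsup_{n\to\infty}\frac{n\log n}{\log(1/U_n)} .
$$
*If the logarithmic or double logarithmic order lies in $(0,\infty)$, the corresponding types are equal.*

*(b) Let $H=\xi_k\xi_k^T$ on $[k,k+1)$ for $k\ge0$, where $\xi_k=(-Q_k(0),P_k(0))^T$. The support points of every N-extremal solution satisfy $2^{-9}\Lambda_{n-1}\le|\lambda_n|\le3\Lambda_{n+1}$ for $n\ge3$.*

*(c) We have $|B(ir)|^2=\sum c_nr^{2n}$, and (2) holds for these supports, with*
$$
c_n=\sum_{j_1\le k_1<j_2\le k_2<\dots<j_n\le k_n}2^{\#\{i:\,j_i<k_i\}}\,P_{j_1}(0)^2K_{k_1j_2}^2\cdots K_{k_{n-1}j_n}^2\,Q_{k_n}(0)^2 .
$$

The single choice $k_i=i$ gives $U_n\ge1/(b_0\cdots b_{n-1})$, which recovers the lower bound for the order in [BS]. The orders in (a) are also accessible through [LRW]. The exact types, the individual eigenvalue bounds and the criterion for asymptotics are not consequences of those estimates.

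Our results concern the moduli of the eigenvalues and do not separate positive from negative ones. We have not optimised the constants.

## 2. Determinants and partitions

For real symmetric $2\times2$ matrices put $\operatorname{adj}N=JNJ^T=(\operatorname{tr}N)\mathbf 1-N$ and
$$
\langle M,N\rangle=\det(M+N)-\det M-\det N=\operatorname{tr}M\operatorname{tr}N-\operatorname{tr}(MN)=\operatorname{tr}(M\operatorname{adj}N).
$$
This form is symmetric and bilinear. On positive semidefinite matrices it is nonnegative, hence monotone in each argument. We use the identities
$$
\langle M,M\rangle=2\det M,\qquad \langle M,N\rangle=\det M\cdot\operatorname{tr}(M^{-1}N),
$$
$$
\langle\xi\xi^T,N\rangle=(J\xi)^TN(J\xi),\qquad\langle\xi\xi^T,\eta\eta^T\rangle=\det(\xi,\eta)^2,
$$
and $\langle CMC^T,CNC^T\rangle=(\det C)^2\langle M,N\rangle$. Note that $k(s,t)=\langle H(s),H(t)\rangle$.

**Balanced splitting.** Suppose $\Omega=\Omega(s,t)$ is invertible, and write $\tilde M=\Omega^{-1/2}M\Omega^{-1/2}$. By continuity there is $x$ such that $X=\Omega(s,x)$ and $Y=\Omega(x,t)$ satisfy $\operatorname{tr}\tilde X=\operatorname{tr}\tilde Y=1$. Then
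$$
\tilde Y=\mathbf 1-\tilde X=\operatorname{adj}\tilde X,\qquad\det X=\det Y,\qquad\operatorname{tr}(\tilde X\tilde Y)=\frac{2\det X}{\det\Omega}.\tag{3}
$$

Since $\nu$ is monotone under inclusion, any $n$ non-overlapping subintervals of $I$ satisfy $\prod\nu(I_j)\le V_n(I)$. In particular, $V_n(I)>0$ implies $V_{n-1}(I)>0$.

**Lemma 6.** *We have $\Lambda_n(I)\le\Lambda_{n+1}(I)$. If $I\subset I'$, then $\Lambda_n(I')\le\Lambda_n(I)$.*

*Proof.* We use the exchange argument for Monge weights, cf. [AST]. For $M>0$ and $N\ge0$, the quotient $\det(M+N)/\det M=\det(\mathbf 1+N^{1/2}M^{-1}N^{1/2})$ decreases as $M$ increases. Hence, using continuity in the singular case,
$$
\nu(s,t)\,\nu(s',t')\le\nu(s,t')\,\nu(s',t)\qquad(s\le s'\le t'\le t).\tag{4}
$$
For a nondecreasing sequence $x$, let $W(x)$ be the product of $\nu$ over consecutive pairs. If $x,y$ have the same index set, then applying (4) factor by factor gives
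$$
W(x)W(y)\le W(x\wedge y)\,W(x\vee y),\tag{5}
$$
where the minimum and maximum are termwise.

Let $I=[s,t]$. Both claims are clear for $n=1$, so let $n\ge2$.

Take partitions $s=x_0\le\dots\le x_{n+1}=t$ and $s=y_1\le\dots\le y_n=t$, and apply (5) on the indices $1,\dots,n$. Append $[x_n,t]$ to $x\wedge y$ and prepend $[s,x_1]$ to $x\vee y$. Both become partitions of $I$ into $n$ intervals. Hence $V_{n+1}(I)V_{n-1}(I)\le V_n(I)^2$.

Next let $I'=[s,t']$ with $t'\ge t$. Take $s=x_0\le\dots\le x_n=t$ and $s=y_1\le\dots\le y_n=t'$. Apply (5) on the indices $1,\dots,n$ and prepend $[s,x_1]$ to $x\vee y$. This gives $V_n(I)V_{n-1}(I')\le V_{n-1}(I)V_n(I')$. Moving the left endpoint is symmetric. ∎

**Lemma 7.** *For real $L,M,N\ge0$ there is $\xi\in\mathbb R^2$ with*
$$
\xi\xi^T\le L,\qquad\langle\xi\xi^T,M\rangle\ge\tfrac12\langle L,M\rangle,\qquad\langle\xi\xi^T,N\rangle\ge\tfrac12\langle L,N\rangle .
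$$

*Proof.* Let $\xi_\theta=L^{1/2}(\cos\theta,\sin\theta)^T$, so that $L=\xi_\theta\xi_\theta^T+\xi_{\theta+\pi/2}\xi_{\theta+\pi/2}^T$. By continuity, for some $\theta$ the two summands have the same pairing with $M$. One of them carries at least half of $\langle L,N\rangle$. ∎

**Lemma 8.** *Let $u,v\in\mathbb R^2$ be linearly independent, and suppose that*
$$
\big(u^T\Omega(s,x)u\big)\big(v^T\Omega(x,t)v\big)\le\gamma^2\det(u,v)^2\qquad(s\le x\le t).
$$
*If $y'=JHf$, $y(s)\in\mathbb Cu$ and $y(t)\in\mathbb Cv$, then $\|y\|\le4\gamma\|f\|$, with norms taken over $[s,t]$.*

*Proof.* Write $y=pu+qv$, so that $q(s)=p(t)=0$. Multiplying the equation by $u^TJ$ gives $q'\,u^TJv=-u^THf$. Therefore
$$
|q'|\le(u^THu)^{1/2}(f^*Hf)^{1/2}/|\det(u,v)|.
$$
The weighted Hardy inequality [Mu] states that
$$
\int_s^t\Big|\int_s^xw_1^{1/2}g\Big|^2w_2(x)\,dx\le4\sup_x\Big(\int_s^xw_1\int_x^tw_2\Big)\int_s^t|g|^2 .
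$$
With $w_1=u^THu$ and $w_2=v^THv$ it gives $\|qv\|\le2\gamma\|f\|$. Symmetrically, $\|pu\|\le2\gamma\|f\|$. ∎

## 3. Proof of Theorem 1

For a linear relation $S$ in $L^2(H)$, let $\mu_n(S)$ be the infimum of all $c$ such that $S$ contains an $n$-dimensional space of pairs $(y,f)$ with $\|f\|\le c\|y\|$. By the spectral theorem, $\mu_n(T)=|\lambda_n|$. Since $\dim T/T_{\min}=\delta$,
$$
\mu_{n-\delta}(T_{\min})\le|\lambda_n|\le\mu_n(T_{\min}).
$$
For compact $I$, let $T_I$ consist of the pairs with $y'=JHf$ and $y$ supported in $I$. For such a pair, the function $y$ is determined pointwise by $f$. Taking a closure does not change $\mu_n$, so $\mu_n(T_{\min})=\inf_I\mu_n(T_I)$. It therefore suffices to prove
$$
2^{-9}\Lambda_{n+1}(I)\le\mu_n(T_I)\le\sqrt8\,\Lambda_{n+1}(I)\qquad(n\ge1).\tag{6}
$$

Fix $I$ and omit it from $V_n$ and $\Lambda_n$. Replacing $H$ by $rH$ divides every $\Lambda_n$ and $\mu_n$ by $r$. For a partition into intervals $I_j=[t_{j-1},t_j]$, write
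$$
\Omega_j=\Omega(I_j),\qquad d_j=\det\Omega_j,\qquad R_j=\Omega_j/d_j .
$$

Estimating singular values by partitions and local Hardy inequalities is classical, see [EEH]. Here the solutions are vector-valued, so naive decoupling costs two conditions at each node. Maximality of the partition will allow us to use only one.

### 3.1 The upper bound

Put $m=n+1$. We may assume $\Lambda_m<\infty$ and rescale so that $V_m=V_{m-1}$. Take a partition attaining $V_m$.

Deleting $I_j$ leaves $m-1$ intervals, so $d_j\ge1$. Merging two neighbours gives $\det(\Omega_j+\Omega_{j\pm1})\le d_jd_{j\pm1}$. Hence $\operatorname{tr}(\Omega_{j\pm1}^{-1}\Omega_j)\le d_j$, and so
$$
R_j\le\Omega_{j\pm1}.\tag{7}
$$

We construct functions $y$ that take constant values $v_j$ on the even intervals. Choose $v_j\in\mathbb C^2$ freely for even $j$ with $0<j<m$, and put $v_0=0$.

- If $m$ is odd, put $v_{m+1}=0$.
- If $m$ is even, take a balanced splitting $\Omega_m=X+Y$. Let $\zeta$ be a real unit eigenvector of $\tilde Y$ with eigenvalue $\theta\ge\frac12$. Put $v_m=cJ\Omega_m^{1/2}\zeta$, with $c\in\mathbb C$ free. By (3),
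$$
v_m^*\Omega_mv_m=d_m|c|^2,\qquad v_m^*Xv_m=\theta d_m|c|^2 .
$$

In both cases there are $m-1=n$ free parameters.

On each odd interval set $f=(J\Omega_j)^{-1}(v_{j+1}-v_{j-1})$. If $m$ is even, set $f=-c\,\theta^{-1}\Omega_m^{-1/2}\zeta$ on the second part of $I_m$, so that $JYf=-v_m$. Set $f=0$ elsewhere, and let $y(t)=\int_{t_0}^tJHf$.

Then $(y,f)\in T_I$. We have $y=v_j$ on $I_j$ for even $j<m$, and $y=v_m$ on the first part of $I_m$ if $m$ is even. Thus
$$
\|y\|^2\ge\sum_{0<j<m,\ j\text{ even}}v_j^*\Omega_jv_j+\Big[\tfrac12d_m|c|^2\Big],
$$
where the bracket is present only for even $m$. In particular, these pairs form an $n$-dimensional space.

Since $J\Omega_j^{-1}J^T=R_j$, an odd interval contributes $(v_{j+1}-v_{j-1})^*R_j(v_{j+1}-v_{j-1})$ to $\|f\|^2$. By (7) and $d_m\ge1$,
$$
\|f\|^2\le4\sum_{0<j<m,\ j\text{ even}}v_j^*\Omega_jv_j+\Big[2d_m|c|^2+|c|^2/\theta\Big]\le8\|y\|^2 .
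$$
This proves the upper bound in (6).

### 3.2 The lower bound

If $V_1=0$, then on $I$ the matrix $H$ is a scalar function times a fixed $\xi\xi^T$. Every pair in $T_I$ then has $y(t)\in\mathbb CJ\xi$, so $\|y\|=0$ and $\mu_n(T_I)=\infty$.

Otherwise, fix any finite $r\in[\Lambda_1,\Lambda_{n+1}]$ and choose $1\le m\le n$ with $\Lambda_m\le r\le\Lambda_{m+1}$. Rescale so that $r=1$. It suffices to show that $\mu_n(T_I)\ge2^{-9}$.

By Lemma 6, $V_m=\max_{k\ge0}V_k$. Take a partition attaining $V_m$.

**Step 1: consequences of maximality.** Let $\Phi(s,t)$ be the supremum of $\prod\det\Omega(K)$ over all finite families of non-overlapping intervals $K\subset[s,t]$. The empty family has product $1$. Then $\Phi(t_0,t_m)=d_1\cdots d_m$. For $x\in I_j$ put
$$
X=\Omega(t_{j-1},x),\quad Y=\Omega(x,t_j),\quad\alpha=\frac{\Phi(t_0,x)}{d_1\cdots d_{j-1}},\quad\beta=\frac{\Phi(x,t_m)}{d_{j+1}\cdots d_m}.
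$$
Families on the two sides of $x$ can be combined. Together with the obvious competitors, this gives
$$
\alpha\beta\le d_j,\qquad\alpha\ge\max(1,\det X),\qquad\beta\ge\max(1,\det Y).\tag{8}
$$
In particular, $\det X\det Y\le d_j$.

Let $S_j$ be the integral of $H$ over an initial part of $I_j$, and $E_j$ its integral over a final part, chosen so that
$$
\operatorname{tr}(\Omega_j^{-1}S_j)=\operatorname{tr}(\Omega_j^{-1}E_j)=\tfrac12 .
$$
Since $\det(\mathbf 1-M)=1-\operatorname{tr}M+\det M$, both $\det(\Omega_j-S_j)$ and $\det(\Omega_j-E_j)$ are at least $d_j/2$. By (8), $\det S_j\le2$ and $\det E_j\le2$.

To the node $t_j$ attach the matrix
$$
L_j=(E_j+R_j)+(S_{j+1}+R_{j+1})\qquad(0\le j\le m),
$$
omitting the first bracket for $j=0$ and the second for $j=m$.

**Step 2: for every $x\in I_j$,**
$$
\langle L_{j-1},X\rangle\,\langle L_j,Y\rangle\le64\,d_j .\tag{9}
$$
We estimate the four parts of $\langle L_{j-1},X\rangle$.

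- Either $S_j\le X$ or $X\le S_j$. Hence $\langle S_j,X\rangle\le2\max(\det X,\det S_j)\le4\alpha$.
- We have $\langle R_j,X\rangle=\operatorname{tr}(\Omega_j^{-1}X)\le2$.
- For $j>1$, extend $I_{j-1}$ up to $x$. This gives $\alpha\ge\det(\Omega_{j-1}+X)/d_{j-1}\ge1+\langle R_{j-1},X\rangle$.
- For $j>1$, cut off the final part of $I_{j-1}$ and join it to $[t_{j-1},x]$. This gives
$$
\alpha\ge\det(\Omega_{j-1}-E_{j-1})\det(E_{j-1}+X)/d_{j-1}\ge\tfrac12\langle E_{j-1},X\rangle .
$$

Adding these, $\langle L_{j-1},X\rangle\le7\alpha+1\le8\alpha$. Symmetrically, $\langle L_j,Y\rangle\le8\beta$. Now (9) follows from (8).

**Step 3: for every $j$,**
$$
\langle L_{j-1},L_j\rangle\ge d_j/64 .\tag{10}
$$
Since $\langle S_j,R_j\rangle=\langle R_j,E_j\rangle=\frac12$, the left side is at least $1+\langle S_j,E_j\rangle$. This proves (10) when $d_j\le64$.

For the remaining case take a balanced splitting $\Omega_j=X+Y$. Then $S_j\le X$ and $E_j\le Y$, and $\det X\le\sqrt{d_j}$ by (3) and (8). Therefore
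$$
\langle S_j,E_j\rangle=d_j\big(\tfrac14-\operatorname{tr}(\tilde S_j\tilde E_j)\big)\ge d_j\big(\tfrac14-\operatorname{tr}(\tilde X\tilde Y)\big)\ge\tfrac14d_j-2\sqrt{d_j}.
$$
For $d\ge64$ we have $1+\frac14d-2\sqrt d\ge d/64$. This proves (10).

**Step 4: one condition per node.** Apply Lemma 7 successively to $L_0,\dots,L_m$. At stage $j$ take $M=\xi_{j-1}\xi_{j-1}^T$ and $N=L_{j+1}$, with undefined matrices replaced by $0$. We obtain vectors $\xi_j$ with $\xi_j\xi_j^T\le L_j$ and
$$
\det(\xi_{j-1},\xi_j)^2\ge\tfrac12\langle\xi_{j-1}\xi_{j-1}^T,L_j\rangle\ge\tfrac14\langle L_{j-1},L_j\rangle\ge2^{-8}d_j .
$$
Put $u_j=J\xi_j$. By (9), for all $x\in I_j$,
$$
(u_{j-1}^TXu_{j-1})(u_j^TYu_j)\le64\,d_j\le2^{14}\det(u_{j-1},u_j)^2 .
$$

Suppose that $(y,f)\in T_I$ satisfies the $m-1$ linear conditions $y(t_j)\in\mathbb Cu_j$ for $0<j<m$. The corresponding conditions at $t_0$ and $t_m$ hold automatically, because $y$ vanishes there. Applying Lemma 8 with $\gamma=2^7$ on each $I_j$ and summing the squares gives $\|y\|\le2^9\|f\|$.

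Since $n>m-1$, every $n$-dimensional subspace of $T_I$ contains a nonzero pair of this kind. Hence $\mu_n(T_I)\ge2^{-9}$. This proves (6) and Theorem 1. ∎

## 4. Proof of Theorem 3

**The identity for integrable $H$.** Let $y(t,z)$ solve the system with $y(a,z)=(0,1)^T$, and put $w(z)=y_2(b,z)$. This is a real entire function of exponential type with $w(0)=1$. Its zeros are simple and are the eigenvalues of $T$. As a function of $z^2$, the product $w(z)w(-z)$ has order at most $\frac12$. Hadamard's theorem therefore gives
$$
|w(ir)|^2=\prod_n(1+r^2/\lambda_n^2).
$$

Write $y(t,ir)=p+iq$ with real vectors $p,q$. Then $p'=-rJHq$ and $q'=rJHp$. Put
$$
u=\det(p,q),\qquad S=pp^T+qq^T .
$$
Differentiating, and using $pq^T-qp^T=uJ^T$, we obtain the closed linear system
$$
u'=r\operatorname{tr}(HS),\qquad S'=2ru\,\operatorname{adj}H,\qquad u(a)=0,\quad S(a)=\operatorname{diag}(0,1).
$$
Consequently
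$$
u(t)=r\int_a^th_2+2r^2\iint_{a<s<x<t}u(s)\,k(s,x)\,ds\,dx,
$$
$$
|w(ir)|^2=S_{22}(b)=1+2r\int_a^buh_1 .
$$
Picard iteration converges because $H$ is integrable. Iterating the first equation and inserting the result into the second gives (1).

**The identity in general.** Under (N) and $c_1<\infty$, the inverse of $T$ is the Hilbert–Schmidt operator
$$
(Gf)(t)=-\binom10\int_a^t(Hf)_2-\binom01\int_t^b(Hf)_1;\tag{11}
$$
see [KW] and [RW, §2]. Its compression $G_c$ to $(a,c)$ is given by the same formula for $H|_{(a,c)}$. As $c\uparrow b$, we have $G_c\to G$ in Hilbert–Schmidt norm, so $\det(1+r^2G_c^2)\to\det(1+r^2G^2)$. The right side of (1) converges by monotone convergence. This proves (1).

**Asymptotics.** If there are finitely many eigenvalues, both sides of each equivalence fail. Otherwise all $c_n$ are positive. By (1) they are the elementary symmetric functions of the numbers $\lambda_j^{-2}$, so Newton's inequalities give $c_n^2\ge c_{n-1}c_{n+1}$. Thus $r_n=(c_{n-1}/c_n)^{1/2}$ is nondecreasing. Let $\tilde n$ be its counting function.

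Let $Z(r)$ denote the function (1). It has order at most $2$. For an entire function of finite order, the logarithms of the maximum modulus and of the maximal term are asymptotically equal [PS, Part IV]. Hence
$$
\int_0^\infty\frac{2r^2}{t^2+r^2}\,\frac{n(t)}t\,dt=\log Z(r)\sim\log\max_nc_nr^{2n}=2\int_0^r\frac{\tilde n(t)}t\,dt .
$$
We use Karamata's Abelian and Tauberian theorem for Stieltjes transforms and the monotone density theorem [BGT, §1.7].

- The left side is asymptotic to $\pi g(r)/\sin(\pi\rho/2)$ if and only if $n\sim g$.
- The right side is asymptotic to the same function if and only if $\tilde n\sim\gamma_\rho g$.

This proves the first equivalence.

For $g(r)=\sigma r^\rho$, the condition $\tilde n\sim\gamma_\rho g$ says that
$$
\rho\log r_n=\log\frac n{\gamma_\rho\sigma}+o(1).
$$
Summing over $n$ gives
$$
-\frac\rho2\log c_n=n\log\frac n{e\gamma_\rho\sigma}+o(n),
$$
which is the right side of (2). Conversely, take differences of the last relation over $[n,(1+\varepsilon)n]$ and $[(1-\varepsilon)n,n]$. Since $r_n$ is monotone, letting $\varepsilon\to0$ recovers the previous relation. ∎

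## 5. Proof of Theorem 4

Let $H$ be integrable on $K$. By Lemma 6,
$$
F_K(r):=\sup_{n\ge0}\log\big(r^nV_n(K)\big)=\sum_{n\ge1}\log^+\frac r{\Lambda_n(K)} .\tag{12}
$$

**Lemma 9.** *For every $p>0$,*
$$
\sum_n\Lambda_n(K)^{-p}\le\sum_{I\in\mathcal D(K)}\nu(I)^p\le C_p\sum_n\Lambda_n(K)^{-p}.
$$

*Proof.* The quantity $\det M/\operatorname{tr}M=1/\operatorname{tr}(M^{-1})$ is increasing in $M>0$. Therefore each child $I'$ of a dyadic interval $I$ satisfies
$$
\nu(I')\le2^{-1/2}\nu(I).\tag{13}
$$

Suppose $\Lambda_m(K)\le r$. In a partition attaining $V_m(K)$, every interval has $\nu\ge V_m(K)/V_{m-1}(K)\ge1/r$. By (13), the dyadic intervals with $\nu\ge1/r$ form a finite tree. Their bisection points cut $K$ into intervals with $\nu<1/r$. So each of the $m$ intervals contains one of these points in its interior. Hence
$$
\#\{n:\Lambda_n(K)\le r\}\le\#\{I\in\mathcal D(K):\nu(I)\ge1/r\},
$$
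which gives the first inequality.

For $k\in\mathbb Z$, let $\mathcal D_k$ be the set of dyadic intervals with $2^{-(k+1)/2}<\nu\le2^{-k/2}$, and put $s_k=2^{(k+3)/2}$. By (13), the intervals in $\mathcal D_k$ do not overlap. Each satisfies $s_k\nu>2$, so $\#\mathcal D_k\cdot\log2\le F_K(s_k)$. By (12),
$$
\sum_{I\in\mathcal D(K)}\nu(I)^p\le C_p'\sum_n\sum_ks_k^{-p}\log^+\frac{s_k}{\Lambda_n(K)}\le C_p\sum_n\Lambda_n(K)^{-p}.\qquad∎
$$

Part (a) of Theorem 4 follows from Lemma 9 and Theorem 1.

For (b), note that $c_1\le C\sum\omega_j^2$. Thus either side of the equivalence implies $c_1<\infty$, and we may use (11). Let $G_{kj}$ be the block of $G$ from $K_j$ to $K_k$. If the $K_j$ do not exhaust $(a,b)$, then $h_1=0$ on the remainder, and $G$ vanishes on functions supported there.

For $j<k$, the block $G_{kj}=G_{jk}^*$ has rank at most one, and
$$
\|G_{kj}\|=2^{-(k-j)/2}\omega_j .\tag{14}
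$$
The block $G_{jj}$ is the inverse of a realisation on $K_j$. We have $\|G_{jj}\|\le\sqrt2\,\omega_j$ and $\Lambda_1(K_j)^{-1}=\nu(K_j)\le\omega_j$. Theorem 1 and Lemma 9 therefore give
$$
\omega_j^p+\|G_{jj}\|_p^p\asymp\omega_j^p+\sum_{I\in\mathcal D(K_j)}\nu(I)^p,
$$
with constants depending only on $p$.

For $p\le1$ the functional $\|\cdot\|_p^p$ is subadditive. By (14),
$$
\Big\|G-\bigoplus_j G_{jj}\Big\|_p^p\le C_p\sum_j\omega_j^p .
$$
So it only remains to show that $G\in\mathfrak S_p$ implies $\sum\omega_j^p<\infty$.

We use the standard absorption argument, cf. [Lu]. Fix $N$ and $q\ge3$. Let $\mathcal J$ be the set of $j\le N$ in one residue class modulo $q$. Multiplying $G$ on both sides by orthogonal projections produces the operator $\sum_{j,k\in\mathcal J}G_{k+1,j}$.

The terms with $k=j$ are mutually orthogonal, and their sum has $\|\cdot\|_p^p=2^{-p/2}\sum_{j\in\mathcal J}\omega_j^p$. In every other term the two indices differ by at least $q-1$, and the smaller index is at most $N$. Summing over the residue classes and using (14), we get
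$$
2^{-p/2}\sum_{j\le N}\omega_j^p\le q\|G\|_p^p+C_p2^{-qp/2}\sum_{j\le N}\omega_j^p .
$$
Choose $q$ so large that the last term can be absorbed, and let $N\to\infty$. ∎

## 6. Proof of Theorem 5

Let $H$ be as in (b). It is integrable on $(0,\infty)$ because the problem is indeterminate. The polynomials
$$
B_k(z)=-1+z\sum_{j<k}Q_j(0)P_j(z),\qquad D_k(z)=z\sum_{j<k}P_j(0)P_j(z)
$$
satisfy $P_k(z)=-P_k(0)B_k(z)+Q_k(0)D_k(z)$ [Ak, p. 14]. The transfer matrix across $[k,k+1]$ is $\mathbf 1+zJ\xi_k\xi_k^T$. By induction, the solution with $y(0,z)=(0,1)^T$ is
$$
y(k,z)=-(D_k(z),B_k(z))^T .
$$

The supports of the N-extremal solutions are the zero sets of the nontrivial real linear combinations of $B$ and $D$ [Ak]. They are therefore spectra of realisations, and Theorem 1 gives (b).

For (c), we have $w=-B$. On $[j,j+1)$ we have $h_2=P_j(0)^2$ and $h_1=Q_j(0)^2$, and $k(s,t)=K_{\lfloor s\rfloor\lfloor t\rfloor}^2$. In the integral defining $c_n$, put $j_i=\lfloor x_{2i-1}\rfloor$ and $k_i=\lfloor x_{2i}\rfloor$. The integrand vanishes if $k_i=j_{i+1}$, and each equality $j_i=k_i$ contributes a volume factor $\frac12$. This gives the stated sum, and Theorem 3 gives (c).

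For (a), the Cauchy–Binet formula gives $\nu(j,k+1)^2=\sum_{j\le p<q\le k}K_{pq}^2$. Replacing nodes $t_i$ by $k_i=\lfloor t_i\rfloor$ shows that $V_n\le U_n$. Conversely, the nodes $t_i=k_i+\frac12$ satisfy $\Omega(t_{i-1},t_i)\ge\frac12\Omega(k_{i-1},k_i+1)$. Hence
$$
2^{-n}U_n\le V_n\le U_n .
$$

Put $F(r)=\sup_n\log(U_nr^n)$ and $N(r)=\sum_n\log^+(r/|\lambda_n|)$, where the $\lambda_n$ are the zeros of $B$. By (12) and part (b),
$$
F(r/6)-O(\log r)\le N(r)\le F(2^9r)+O(\log r).
$$
Multiplying $r$ by a constant and adding $O(\log r)$ change none of the orders and types listed in (a). So these quantities agree for $F$ and $N$. In particular, $\sum U_nz^n$ is entire of finite order, and the logarithm of its maximum modulus is asymptotic to $F$.

It remains to compare $N$ with $\log M_B$, where $M_B$ is the maximum modulus of $B$. By M. Riesz's theorem, $B$ has minimal exponential type [Ak]. Hadamard's theorem then shows that its order equals the convergence exponent of its zeros, which is the order of $N$.

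If this order is zero, then by [Bo, (3.5.4)]
$$
N(r)\le\log M_B(r)\le N(r)+r\int_r^\infty\frac{n(t)}{t^2}\,dt .
$$
Suppose that $N(r)=O(\varphi(r)\log r)$, where $\varphi(r)=(\log r)^\alpha$ or $\varphi(r)=(\log\log r)^\alpha$. Since $n(t)\log t\le N(t^2)$, we have $n(t)=O(\varphi(t))$. The integral term is therefore $O(\varphi(r))$.

Taking $\alpha$ slightly larger than the relevant order of $N$ shows that $N$ and $\log M_B$ have the same logarithmic and double logarithmic orders. It also shows that they have the same types when these orders lie in $(0,\infty)$. If one of these orders is infinite for $N$, it is infinite for $\log M_B\ge N$ as well. This proves (a). ∎
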